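\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\Arg}{\operatorname{Arg}}

\begin{document}

\title[Non-uniqueness and blow-up for the INLS]
{On non-uniqueness and self-similar blow-up for the inhomogeneous nonlinear Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the focusing equation $i\partial_tu+\Delta u=-|x|^{-\alpha}|u|^\beta u$ for $d\geq2$, $0<\alpha<2$ and every power strictly between the mass-critical and energy-critical ones. Its well-posedness theory reaches down to the critical Sobolev index $s_c$. We prove that uniqueness fails immediately below this index: one datum, lying in $H^s$ for all $s<s_c$, gives rise to infinitely many solutions which conserve mass and have finite energy at positive times. We also construct $H^1$ solutions with self-similar blow-up. Both results rest on the existence of a self-similar profile, which we prove in the whole range by a winding number argument, with no small parameter and no computer assistance. The passage from a profile to non-uniqueness needs no spectral assumption, and it also applies to the cubic Schr\"odinger equation in three dimensions.
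\end{abstract}

\maketitle

\section{Introduction}
The subject of this paper is the Cauchy problem for the focusing inhomogeneous nonlinear Schr\"odinger equation (INLS)
\begin{equation}\label{INLS}
\left\{
\begin{aligned}
&i\partial_tu+\Delta u=-|x|^{-\alpha}|u|^\beta u,\quad (t,x)\in\R\times\R^d,\\
&u(0,x)=u_0(x),
\end{aligned}
\right.
\end{equation}
with $0<\alpha<2$ and $\beta>0$. Setting $\alpha=0$ gives the usual nonlinear Schr\"odinger equation (NLS). The scaling $u\mapsto\lambda^\sigma u(\lambda^2t,\lambda x)$ preserves both the equation and the $\dot H^{s_c}$ norm, where
$$\sigma=\frac{2-\alpha}{\beta},\qquad s_c=\frac d2-\sigma .$$
We work in the intercritical case
\begin{equation}\label{range}
d\geq2,\qquad 0<s_c<1 .
\end{equation}

Local well-posedness in $H^1$ is due to Genoud-Stuart \cite{GS}, and Guzm\'an \cite{GU} treated $H^s$ with $s>s_c$. Kim-Lee-Seo \cite{KLS} reached the critical case $s=s_c$ for a range of parameters with $0\leq s_c<1/3$, and a Lorentz space approach was given by Aloui-Tayachi \cite{AT}. At the endpoints $s_c=0$ and $s_c=1$, scattering below the ground state has since been obtained in \cite{LMZ} and \cite{Pa}.

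This theory leaves two basic questions. The first is whether the equation still determines its solution when $s<s_c$. For the NLS the flow is known to be discontinuous there \cite{CCT}, but this says nothing about uniqueness. The second is how large solutions break down. Blow-up is known from virial arguments \cite{Fa,Di}, bounds on its rate are given in \cite{CF}, and collapsing rings were constructed in \cite{YL}. The expected mechanism, however, is self-similar collapse \cite{SS}. For the NLS such solutions have been constructed for small $s_c$ \cite{KL,MRS,BMR}, and with computer assistance for particular exponents, including the cubic equation in $\R^3$ \cite{DS,DF}. We know of no such result for $\alpha>0$.

We address both questions in the whole range \eqref{range}. Let
$$\mathcal X^s_T=C([0,T];H^s)\cap C((0,T];H^1).$$
An element of $\mathcal X^s_T$ is called a solution if it solves the equation for $t>0$ and takes the given datum at $t=0$. Our first result says that $s_c$ is the threshold for uniqueness.

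\begin{thm}\label{Thm1}
Let $0<\alpha<2$ and assume \eqref{range}. There are $T>0$ and a radial function $u_0$, smooth away from the origin, for which \eqref{INLS} has infinitely many solutions in $\bigcap_{s<s_c}\mathcal X_T^s$. Each of them satisfies Duhamel's formula and conserves mass on $[0,T]$, and $\|\nabla u(t)\|_{L^2}\sim t^{-(1-s_c)/2}$.

In contrast, for $d\geq3$ and any datum, \eqref{INLS} has at most one solution in $\mathcal X_T^{s_c}$.
\end{thm}

For the second question, let $\omega\in\R$, $\kappa=\sigma+i\omega$ and
\begin{equation}\label{S}
S(t,x)=\lambda^{-\kappa}Q(|x|/\lambda),\qquad \lambda=\lambda(t)=\sqrt{-2t},\quad t<0 .
\end{equation}
Then $S$ solves the equation when
\begin{equation}\label{prof}
Q''+\frac{d-1}{r}Q'+i(rQ'+\kappa Q)+r^{-\alpha}|Q|^\beta Q=0 .
\end{equation}
We call $Q$ \textit{regular} if it has a nonzero limit as $r\to0$ and $rQ'=O(r^{2-\alpha})$ there. A \textit{profile} is a regular solution of \eqref{prof} with $|Q|+r|Q'|=O(r^{-\sigma})$ as $r\to\infty$.

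\begin{thm}\label{Thm2}
Let $0<\alpha<2$ and assume \eqref{range}. There are $\omega\in\R$, a profile $Q$ and a radial solution $u\in C([-T,0);H^1)$ such that, as $t\uparrow0$,
$$\lambda^{\kappa}u(t,\lambda\,\cdot)\to Q\ \text{ in }\dot H^1,\qquad \|u(t)\|_{\dot H^{s_c}}^2\sim\log\frac1{|t|}.$$
In particular $u$ blows up at the self-similar rate $\|\nabla u(t)\|_{L^2}\sim|t|^{-(1-s_c)/2}$.
\end{thm}

Most of the work goes into the following proposition.

\begin{prop}\label{Prop}
If $0<\alpha<2$ and \eqref{range} holds, then \eqref{prof} has a profile for some $\omega\in\R$.
\end{prop}

We deduce both theorems from the mere existence of a profile, and this step also allows $\alpha=0$. For $(d,\alpha,\beta)=(3,0,2)$, the quantitative main theorem of Donninger-Sch\"orkhuber \cite{DS} provides a smooth nonzero radial solution of the profile equation with $|Q|+r|Q'|=O(r^{-1})$. After a rescaling this is a profile in our sense, and we obtain:

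\begin{cor}\label{cor}
Theorem \ref{Thm1} holds for $i\partial_tu+\Delta u=-|u|^2u$ in $\R^3$, with $s_c=1/2$.
\end{cor}

To prove Proposition \ref{Prop} we shoot from infinity, as in \cite{PS,BMR,DF}, with $\omega$ and the amplitude as parameters. We then show that the mismatch at the origin has nonzero winding number along a large rectangle. On this rectangle the solution follows a slow manifold down to a small radius, where it is close to one distinguished solution $P_*$ of the standing wave equation. The winding number is nonzero because $P_*$ changes sign, and this is forced by the weight $|x|^{-\alpha}$. We prove it from the positivity of a Borel transform when $\beta\leq2$, and by an argument of Sonin type when $\beta>2$.

The idea that an unstable self-similar solution produces non-uniqueness is due to Jia-\v Sver\'ak \cite{JS}; see \cite{ABC} for forced fluids and \cite{HW,GHLL} for the heat equation. The main difficulty in that scheme is to find an unstable eigenvalue. Here one is always present. The function $\partial_tS$ solves the linearized equation, and by symplectic duality it produces a mode which grows like $\lambda^{2-2s_c}$ relative to $S$. We pass from linear to nonlinear instability as in Henry \cite{He}, and we solve the equation starting from the singular time as in Merle \cite{Me}. For the NLS, finite energy solutions converging to a given profile were obtained by a different method in \cite{ZL}.

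\begin{rem}
Our proof of Proposition \ref{Prop} does not cover $\alpha=0$, where $P_*\equiv1$. We also do not treat $d=1$, $s_c\geq1$, or the stability of the profile.
\end{rem}

\noindent\textit{Outline of paper.}
Proposition \ref{Prop} is proved in Section \ref{sec2}. In Section \ref{sec3} we cut off $S$ and estimate the nonlinearity near the resulting approximate solution. These estimates give Theorem \ref{Thm2} in Section \ref{sec4}, and Theorem \ref{Thm1} and Corollary \ref{cor} in Section \ref{sec5}.

We write $C$ and $c$ for positive constants that may depend on $d,\alpha,\beta$ and may change from line to line. As usual $A\lesssim B$ means $A\leq CB$, and $A\sim B$ means $A\lesssim B\lesssim A$.

\section{Proof of Proposition \ref{Prop}}\label{sec2}
In this section $s=s_c$, $X=r^2$, $\tau=\log r$, and a dot denotes $d/d\tau$. We put the amplitude into a coupling constant $g\geq0$ and study
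\begin{equation}\label{Qg}
\ddot Q+(d-2)\dot Q+iX(\dot Q+\kappa Q)+WQ=0,\qquad W=g\,r^{2-\alpha}|Q|^\beta .
\end{equation}
Then $g^{1/\beta}Q$ solves \eqref{prof}. Gronwall's inequality for $|\dot Q|^2+|Q|^2+\frac2{\beta+2}W|Q|^2$ shows that solutions exist for all $\tau\in\R$.

\subsection{Solutions from infinity}

\begin{lem}\label{tame}
Let $0\leq\alpha<2$. For each $(g,\omega)$, \eqref{Qg} has a solution, depending continuously on $(g,\omega)$, such that $q=r^\kappa Q$ satisfies $|q-1|+|\dot q|=O(X^{-1})$ and has bounded $\tau$-derivatives of all orders as $\tau\to\infty$. We call it the tame solution. Every profile has the form $kQ$ with $k\neq0$, where $Q$ is tame for $g=|k|^\beta$.
\end{lem}

\begin{proof}
The equation for $q$ is
$$\ddot q+(d-2-2\kappa+iX)\dot q=f(q):=\big(\kappa(d-2-\kappa)-g|q|^\beta\big)q .$$
Since $\Re(d/2-1-\kappa)=s-1<0$, a solution with $q,\dot q$ bounded at infinity satisfies
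\begin{equation}\label{int}
\dot q(X)=-\int_0^\infty e^{iz/2}\Big(1+\frac zX\Big)^{d/2-1-\kappa}\frac{f(q(X+z))}{2(X+z)}\,dz .
\end{equation}
After one integration by parts, the right side is at most $CX^{-1}\sup_{[X,\infty)}(|f|+|\dot f|)$. Hence \eqref{int}, together with $q=1-\int_\tau^\infty\dot q$, is a contraction on the set $|q-1|+|\dot q|\leq1/2$ for large $X$, locally uniformly in $(g,\omega)$. Differentiating \eqref{int} bounds the higher derivatives by induction.

For a profile, the same estimate shows that $\dot q\to0$ and that $q$ has a limit $k$. It also shows that $k=0$ forces $q\equiv0$. Thus $q/k$ is the fixed point above.
\end{proof}

From now on $Q$ is the tame solution, and we look for $(g,\omega)$ which makes it regular. The function $P=e^{iX/4}Q$ solves
\begin{equation}\label{P}
\ddot P+(d-2)\dot P+(W+\Omega-isX)P=0,\qquad\Omega=X^2/4-\omega X .
\end{equation}
Let $m=r^{d-2}|P|^2$, $J=r^{d-2}\Im(\bar P\dot P)$ and $\mu=\dot P/P=-h+iY$. Then
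\begin{equation}\label{flux}
\dot J=sXm,\qquad J=mY,\qquad g^{2/\beta}m=X^{s-1}W^{2/\beta}.
\end{equation}
As $\tau\to\infty$ we have $Y/X\to1/2$, $W\to g$ and $J\to\infty$. The flux $J$ is strictly increasing. We let $\tau_0$ be its zero, with $\tau_0=-\infty$ if there is none. Then $\tau_0$ is continuous in $(g,\omega)$, and $P$ can vanish only at $\tau_0$.

For any constant $\theta$, a direct computation gives
\begin{multline}\label{Poh}
\frac d{d\tau}\Big[m\Big(|\mu|^2-2\theta h+\frac{2W}{\beta+2}\Big)\Big]\\
=m\Big[(2\theta+2-d)|\mu|^2+2\Big(\frac{d-\alpha}{\beta+2}-\theta\Big)W+2(h-\theta)\Omega+2sXY\Big].
\end{multline}
Both sides extend continuously across a zero of $P$.

When $g=0$, every solution of \eqref{Qg} satisfies
$$\frac d{d\tau}\Big[r^{d-2}\big(|\dot Q+\kappa Q|^2-|\kappa Q|^2\big)\Big]=2(1-s)r^{d-2}|\dot Q|^2 .$$
The bracket tends to zero at infinity for the tame solution, and at the origin for a regular solution. Therefore, for $g=0$ and all $\tau$,
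\begin{equation}\label{lin}
|\dot Q+\kappa Q|<|\kappa Q|\ \text{ if $Q$ is tame},\qquad |\dot Q+\kappa Q|>|\kappa Q|\ \text{ if $Q$ is regular}.
\end{equation}
In particular, a regular tame solution has $g>0$ and yields a profile.

\subsection{The condition at the origin}

\begin{lem}\label{reg}
There is a continuous function $M=M(W,X,\omega)$ satisfying
$$|M|<\sigma,\qquad 0<\Im M\leq CX,\qquad |\Im M(W,X,\omega)-\Im M(W',X,\omega)|\leq CX|W-W'|,$$
with the following property. Given $C_1$, let $\ell$ be large enough, and suppose that
\begin{equation}\label{C1}
(1+|\omega|)X+W+W^{2/\beta}|\mu|^2\leq C_1
\end{equation}
at some $\tau_1$. If $\dot P=MP$ at some $\tau\leq\tau_1-\ell$, then $Q$ is regular. Moreover, if $g=0$, then for $\tau\leq\tau_1-\ell$ the number $M$ is the value of $\mu$ for the regular solution.
\end{lem}

\begin{proof}
Let $\delta$ be small, and prescribe at some point values $W\leq\delta$ and $(1+|\omega|)X\leq\delta^2$. Let $z\leq0$ be the displacement in $\tau$ from this point. We solve
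$$\mu(z)=\int_{-\infty}^ze^{(d-2)(z'-z)}\big(-\mu^2-W-\Omega+isX\big)(z')\,dz',$$
where $W(z)=W\exp\big((2-\alpha)z+\beta\int_0^z\Re\mu\big)$. This is a contraction on the set $|\mu(z)|\leq C\delta e^{(2-\alpha)z}$. The fixed point is Lipschitz in $W$ and describes a regular solution. Put $M=\mu(0)$. Then
$$M=-\frac W{d-\alpha}+O(\delta^2),\qquad \Im M=sX\int_{-\infty}^0\exp\Big(dz+2\int_0^z\Re\mu\Big)dz .$$
We extend $M$ by replacing $W$ with $\min\{W,\delta\}$ and $X$ with $\min\{X,\delta^2/(1+|\omega|)\}$. The stated bounds follow.

For large $\ell$ we have $(1+|\omega|)X\leq\delta^2$ on $\tau\leq\tau_1-\ell$. It remains to exclude $\mu=M$ at such a point when $W>\delta$. Since $s<1$, we can fix $\theta$ with $\frac{d-2}2<\theta<\frac{d-\alpha}{\beta+2}$. Let
$$\mathcal P=X^{s-1}W^{2/\beta}\Big(|\mu|^2-2\theta h+\frac{2W}{\beta+2}\Big),\qquad X_1=X(\tau_1).$$
For $\tau\leq\tau_1$ we have $|\Omega|+X\lesssim X/X_1$. So \eqref{flux} and \eqref{Poh} give
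$$\dot{\mathcal P}\geq X^{s-1}W^{2/\beta}(cW-CX/X_1)\geq-CX^{s-1}(X/X_1)^{1+2/\beta}.$$
Hence $\mathcal P\leq CX_1^{s-1}$ for $\tau\leq\tau_1$, with $C$ depending on $C_1$. On the other hand, if $W>\delta$ and $\mu=M$, then $h=\delta/(d-\alpha)+O(\delta^2)$ and so $\mathcal P\geq c_\delta X^{s-1}$. As $s<1$, this is impossible for large $\ell$.
\end{proof}

\subsection{The slow manifold}
Put $D=W-Y^2+\Omega$ and
$$K^2=4Y^2+\beta W,\qquad \Gamma=2(d-1)Y^2-2sXY+X^2/2-\alpha W .$$
Where $P\neq0$, equation \eqref{P} becomes
\begin{gather}
\dot X=2X,\qquad\dot Y=(2h+2-d)Y+sX,\qquad\dot W=(2-\alpha-\beta h)W,\label{slow}\\
\dot h=D+h^2+(2-d)h,\qquad\dot D=2D-K^2h+\Gamma.\label{fast}
\end{gather}
Thus $(h,D)$ is an oscillator of frequency $K$. We remove its forcing to high order by the usual normal form iteration.

Write the vector field in \eqref{slow} as $\mathcal A+h\mathcal B$, and give $X,Y,W$ the weights $1,1,2$. We say that a function has \textit{degree} $j$ if it is a polynomial divided by a power of $K^2$ and all its homogeneous parts have weight at most $j$. The fields $\mathcal A$ and $\mathcal B$ preserve degree. A function of degree $j$ is $O(K^j)$ on the region $X\lesssim K$, $K\geq1$.

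Starting from $h_0=\Gamma/K^2$, define
\begin{gather*}
D_N=(\mathcal A+h_N\mathcal B)h_N-h_N^2-(2-d)h_N,\\
\Gamma_N=\Gamma-K^2h_N+2D_N-(\mathcal A+h_N\mathcal B)D_N,\qquad h_{N+1}=h_N+\Gamma_N/K^2 .
\end{gather*}
By induction, $\Gamma_N$ has degree $-2N$, while $h_N-h_0$ and $D_N-D_0$ have degree $-2$. The differences $z_1=h-h_N$ and $z_2=D-D_N$ satisfy
\begin{equation}\label{z}
\dot z_1=z_2+(h+h_N+2-d-\mathcal Bh_N)z_1,\qquad \dot z_2=2z_2-(K^2+\mathcal BD_N)z_1+\Gamma_N .
\end{equation}
We set $\mathcal E=(z_1^2+z_2^2/K^2)^{1/2}$.

Suppose that, as $\tau\to\infty$, we have $K\to\infty$, $X\lesssim K$, and all derivatives of $h$ are bounded. Then
\begin{equation}\label{start}
\mathcal E=O(K^{-2N-2}).
\end{equation}
Indeed, let $j\leq2N$. If $z_1$ and all its derivatives are $O(K^{-j})$, the first equation of \eqref{z} gives the same for $z_2$, and the second then improves the bound on $z_1$ to $O(K^{-j-2})$. In particular, \eqref{start} holds for tame solutions.

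We measure the frequency by
$$\Lambda=\max\big\{(|\omega|X)^{1/2},\ X,\ (W^{2/\beta}Y_+)^{\beta/(4+\beta)}\big\}.$$
By \eqref{flux}, $W^{2/\beta}Y=g^{2/\beta}X^{1-s}J$. Hence $\Lambda$ is continuous, increases from $0$ to $\infty$, and
\begin{equation}\label{grow}
\Lambda(\tau')\geq e^{c(\tau'-\tau)}\Lambda(\tau)\qquad(\tau'\geq\tau).
\end{equation}
We shall also use $\Theta=W^{2/\beta}Y/X$, which satisfies
\begin{equation}\label{Theta}
\dot\Theta=sW^{2/\beta}-2s\Theta=s(X/Y-2)\Theta,\qquad\Theta(\infty)=g^{2/\beta}/2 .
\end{equation}

\begin{lem}\label{adi}
For each $\eta\in(0,1)$ there is $A$ such that the following holds if $N$ is large and then $\Lambda_0$ is large. Suppose that $\tau\geq\tau_0$, that $\Lambda(\tau)\geq\Lambda_0$, and that
$$\omega\leq0\quad\text{or}\quad g\geq\eta\omega^2\quad\text{or}\quad X\geq(4+\eta)\omega .$$
Then $P(\tau)\neq0$ and
\begin{equation}\label{adi1}
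\Lambda/A\leq K\leq A\Lambda,\qquad|h|+|D|\leq A,\qquad\mathcal E\leq C_N\Lambda^{-2N-1},
\end{equation}
where $C_N$ does not depend on $\Lambda_0$. Moreover,
\begin{equation}\label{adi2}
\frac d{d\tau}\frac YX\leq-\frac14\frac YX\qquad\text{whenever }Y\geq2X .
\end{equation}
\end{lem}

\begin{proof}
We argue by continuity from $\tau=\infty$, assuming that $\Lambda\leq A_1K$ and $\mathcal E\leq K^{-1}$ on $[\tau,\infty)$. For large $\tau$ this holds by \eqref{start}, since $K/X$ and $\Lambda/X$ tend to $1$.

The assumption gives $|h|+|D|\leq A_2$, where $A_2$ depends only on $A_1$ once $\Lambda_0$ is large. In particular $P$ stays away from zero on bounded intervals. It also gives $|W-Y^2|\leq3\Lambda^2$, and then the third term in $\Lambda$ forces $K\lesssim\Lambda$.

By \eqref{slow} we have $|\dot K|\lesssim K$, so \eqref{z} gives
$$|\dot{\mathcal E}|\leq C_0\mathcal E+C_NK^{-2N-1}$$
with $C_0$ independent of $N$. For large $N$ we can integrate this from infinity, using \eqref{start} and \eqref{grow}. The result is $\mathcal E\leq C_N\Lambda^{-2N-1}$, which improves the second assumption.

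To improve the first one, note that $|\Omega|\leq|D|+W+Y^2\leq CK^2$. So it suffices to prove $K\geq\varepsilon X$ for some $\varepsilon=\varepsilon(\eta)$ independent of $A_1$. Suppose that $K<\varepsilon X$ at $\tau$. Then $|X-4\omega|\leq C\varepsilon^2X$, so for small $\varepsilon$ we must have $\omega>0$ and $g\geq\eta\omega^2$. Also $K(\tau)\leq5\varepsilon\omega$. This gives $\Theta(\tau)\leq C\varepsilon\omega^{4/\beta}$, and $|D|\leq A_2\leq\varepsilon^2\omega^2$ on $[\tau,\infty)$.

While $X\leq(4+4\varepsilon^2)\omega$, either $W\leq\omega^2$ or $Y\geq\omega/2$, and so $\dot\Theta\leq\omega^{4/\beta}+10\Theta$. This stage has length $O(\varepsilon^2)$, so it ends with $\Theta\leq C\varepsilon\omega^{4/\beta}$. Afterwards $Y^2\geq\Omega-\varepsilon^2\omega^2\geq\frac34\Omega$, which gives
$$X/Y-2\leq C\omega\,\big(X(X-4\omega)\big)^{-1/2}.$$
The integral of the right side in $\tau$ is an absolute constant. By \eqref{Theta}, $g^{2/\beta}\leq C\varepsilon\omega^{4/\beta}$, a contradiction for small $\varepsilon$. This proves \eqref{adi1}.

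Finally, if $Y\geq2X$, then $h_0\leq\frac{d-1}2+\frac1{32}$, and so $2h-d\leq-3/4$. Now \eqref{adi2} follows from $\frac d{d\tau}(Y/X)=s+(2h-d)Y/X$.
\end{proof}

When $\omega$ is large and $g$ is small, Lemma \ref{adi} stops at $X\approx4\omega$. We show that the flux runs out there.

\begin{lem}\label{edge}
There is $\eta\in(0,1)$ such that, if $\omega=L$ is large and $0\leq g\leq\eta L^2$, then $X(\tau_0)\geq3L$ and $P(\tau_0)\neq0$.
\end{lem}

\begin{proof}
We take $\varepsilon$ small, then $\eta$ small, then $L$ large. Apply Lemma \ref{adi} with $\varepsilon$ in place of $\eta$. It shows that $h,D=O_\varepsilon(1)$ and $Y\geq c\sqrt\varepsilon X$ for $X\geq X_+:=(4+\varepsilon)L$. In this region $Y\leq X/2$ as long as $W\leq L^2$, and then $\Theta\leq g^{2/\beta}/2$ by \eqref{Theta}. By continuity from infinity, $W\leq C_\varepsilon\eta L^2$ for $X\geq X_+$.

Let $\mathcal H=|\mu|^2+\frac2{\beta+2}W+\Omega$, and let the subscript $+$ denote values at $X_+$. Then $Y_+/(\sqrt\varepsilon L)$ is close to $1$, and $\mathcal H_+\leq3\sqrt\varepsilon LY_+$. From \eqref{Poh},
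$$\frac d{d\tau}(m\mathcal H)=m\Big[(2-d)|\mu|^2+\frac{2(d-\alpha)}{\beta+2}W+2sXY+d\Omega+\frac{X^2}2\Big].$$
Consider the zone $|X-4L|\leq\varepsilon L$, $\tau\geq\tau_0$, where $|\Omega|\leq2\varepsilon L^2$. As long as $|\mu|^2\leq L^2/d$, the bracket is at least $5L^2$, while $\dot J\leq5Lm$. Hence $m\mathcal H-4\sqrt\varepsilon LJ$ is increasing, and so it is at most $-\sqrt\varepsilon LJ_+$. This means that
$$|\mu|^2+\frac{2W}{\beta+2}+\frac{\sqrt\varepsilon LJ_+}m\leq4\sqrt\varepsilon LY-\Omega\leq\frac{|\mu|^2}2+10\varepsilon L^2 .$$
So the bound on $\mu$ persists, and throughout the zone $W\leq L^2$ and $y:=(m/m_+)^{1/2}\geq c$. In particular $P\neq0$ there.

It remains to rule out $X(\tau_0)<(4-\varepsilon)L$. In that case \eqref{flux} gives $\int y^2d\tau\leq C$ over the zone. Also $W\leq C_\varepsilon\eta L^2y^\beta$. Interpolating with $W\leq L^2$ and using $y\geq c$, we get $Wy\leq C_\varepsilon\eta^{\min\{1,1/\beta\}}L^2y^2$. By \eqref{fast},
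$$\ddot y=\big(\tfrac14(d-2)^2-D\big)y\geq(-\Omega-W)y .$$
Integrate this against a bump function of integral one supported in $(4-\varepsilon)L<X<(4-\varepsilon/2)L$, where $-\Omega\geq\varepsilon L^2/3$. We obtain
$$c\varepsilon L^2\leq C_\varepsilon\eta^{\min\{1,1/\beta\}}L^2+C_\varepsilon,$$
which is false.
\end{proof}

\subsection{The limit equation}
For large $\omega$ and bounded $\rho=\sqrt{\omega X}$, equation \eqref{P} is close to
\begin{equation}\label{inner}
P''+\frac{d-1}\rho P'-P+\rho^{-\alpha}|P|^\beta P=0 .
\end{equation}
A positive solution of \eqref{inner} gives a solution of \eqref{slow}--\eqref{fast} through
$$X=Y=0,\qquad W=\rho^{2-\alpha}P^\beta,\qquad D=W-\rho^2,\qquad h=-\rho P'/P .$$

\begin{lem}\label{star}
Let $N$ be large. There is exactly one real solution $P_*$ of \eqref{inner} on $(0,\infty)$ which, for large $\rho$, is positive and satisfies $W\sim\rho^2$ and $\mathcal E=O(\rho^{-2N-1})$. It does not depend on $N$, and it has a zero.
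\end{lem}

\begin{proof}
Let $\gamma=\alpha/\beta$, $n=d+2\gamma$ and $a=\gamma(\gamma+d-2)$. Then
$$0<a\leq(n-2)^2/4,\qquad 2<n<2+4/\beta,$$
the last inequality being equivalent to $s<1$. For $P=\rho^\gamma v$ with $v>0$, equation \eqref{inner} reads
\begin{equation}\label{v}
v''+\frac{n-1}\rho v'+\Big(\frac a{\rho^2}-1+v^\beta\Big)v=0 .
\end{equation}
In terms of $\xi=v'/v$, this says that $v^\beta$ equals $V:=1-\xi'-\xi^2-\frac{n-1}\rho\xi-\frac a{\rho^2}$. The identity $V'=\beta\xi V$ is equivalent to
\begin{equation}\label{xi}
\xi''+\beta\xi=\frac{2a}{\rho^3}+\beta\xi\Big(\xi^2+\frac{n-1}\rho\xi+\frac a{\rho^2}\Big)-\Big(\frac{n-1}\rho\xi+\frac{2-\beta}2\xi^2\Big)' .
\end{equation}

\textit{Existence.} Consider the Banach algebra of Laplace transforms $f(\rho)=\int_0^\infty e^{-\rho z}\hat f(z)dz$ with norm $\|f\|_R=\int_0^\infty e^{-Rz}|\hat f|dz$. Here $\|\rho^{-1}\|_R=R^{-1}$. The operators $(\partial^2+\beta)^{-1}$ and $-\partial(\partial^2+\beta)^{-1}$ multiply $\hat f$ by the bounded positive functions $1/(z^2+\beta)$ and $z/(z^2+\beta)$. So for every large $R$, \eqref{xi} is solved by iteration from $0$ in a ball $\|\xi\|_R\leq CR^{-3}$. It follows that
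$$\xi=\frac{2a}{\beta\rho^3}+O(\rho^{-4}),\qquad\xi^{(j)}=O(\rho^{-3-j}).$$
Then $v=V^{1/\beta}$ solves \eqref{v}, and we let $P_*$ be the continuation of $\rho^\gamma v$. The bound on $\mathcal E$ follows from \eqref{start}.

\textit{Uniqueness.} Any solution as in the statement satisfies $W-\rho^2=D_N(W)+O(\rho^{-2N})$ and $h=h_N(W)+O(\rho^{-2N-1})$. Hence, for two such solutions, the difference $w$ of the functions $v$ satisfies $|w|+|w'|=O(\rho^{-2N})$. On the other hand, $\rho^{(n-1)/2}w$ solves an equation of the form $y''+(\beta+O(\rho^{-2}))y=0$, and no nonzero solution of this tends to zero together with its derivative. So $w=0$ if $N$ is large.

\textit{The zero.} Suppose that $v>0$ on $(0,\infty)$. We claim that $\xi>0$ on $(0,\infty)$.

If $\beta\leq2$, every term of the iteration preserves the condition $\hat\xi\geq0$. By Landau's theorem, the Laplace transform of a nonnegative function is singular at its abscissa of convergence \cite[Ch.~II, Theorem 5b]{W}. Since $v'/v$ is real analytic on $(0,\infty)$, the integral converges for all $\rho>0$, and the claim follows.

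If $\beta>2$, then $2<n<4$. The function $\psi=\rho^{(n-1)/2}v'$ solves $\psi''+k\psi=f$, where
$$k=(\beta+1)v^\beta-1-\Big(\frac{n^2-1}4-a\Big)\rho^{-2},\qquad f=2a\rho^{(n-7)/2}v .$$
The Sonin function $\mathcal S=\psi'^2+k\psi^2-2f\psi$ tends to zero at infinity. Where $\psi>0$,
$$\mathcal S'=k'\psi^2-2f'\psi\geq\Big(\frac{n^2-1}2-6a\Big)\frac{\psi^2}{\rho^3}+\frac{7-n}\rho f\psi>0,$$
because $n^2-1>3(n-2)^2$. So $\mathcal S<0$ at the largest zero of $\psi$, if there is one. But $\mathcal S=\psi'^2\geq0$ at such a point. This proves the claim.

Now $v<1$, and $y=\rho P_*'/P_*>\gamma$ satisfies
$$\rho y'=-y^2-(d-2)y+\rho^2(1-v^\beta)\leq-y^2/2$$
for small $\rho$. Hence $y$ blows up at some positive $\rho$, a contradiction.
\end{proof}

\subsection{The winding number}
We fix the constants in the following order. First take $\eta$ from Lemma \ref{edge} and $A$ from Lemma \ref{adi}. Then take $N$ large, and $\Lambda_0$ large, with $P_*>0$ on $[\Lambda_0,\infty)$. Define $\tau_1=\tau_1(g,\omega)$ by $\Lambda(\tau_1)=\Lambda_0$, and put $X_1=X(\tau_1)$ and $\tau^\sharp=\max\{\tau_0,\tau_1\}$.

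If $g=0$, or if \eqref{adi1} holds at $\tau_1$, then \eqref{C1} holds at $\tau_1$ with a fixed $C_1$. Choose $\ell$ as in Lemma \ref{reg} for this $C_1$, and such that $P_*$ has a zero in $(\Lambda_0e^{-\ell},\Lambda_0)$ but does not vanish at $\Lambda_0e^{-\ell}$. Put
$$\tau_2=\tau_1-\ell,\qquad b(g,\omega)=\Im\big(\bar P(\dot P-MP)\big)(\tau_2).$$
Note that $b<0$ if $\tau_0\geq\tau_1$, and that $\tau_0<\tau_2$ if $b>0$.

Finally take $G$ large, then $L$ large, and let
$$\mathcal R=\{(g,\omega):0\leq g\leq GL^2,\ |\omega|\leq L\}.$$
Its boundary consists of the side $g=0$, the segment of Lemma \ref{edge}, on which $\tau_0>\tau_1$, and a remaining arc $\Sigma$. On $\Sigma$, Lemma \ref{adi} applies for all $\tau\geq\tau^\sharp$. Together with \eqref{lin}, this shows that $P\neq0$ on $[\tau^\sharp,\infty)$ at every point of $\partial\mathcal R$.

\subsubsection{The sign of $b$}
We show that $b>0$ on the sides $\omega=-L$ and $g=GL^2$. Consider a point of $\Sigma$ where $b\leq0$.

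If $\tau_0<\tau_1$, then on $[\tau_2,\tau_1]$ the function $p=P/P(\tau_1)$ solves an equation with bounded coefficients and data, so it is bounded. Also, by \eqref{flux},
\begin{equation}\label{Y1}
Y(\tau_1)\leq\frac1{m(\tau_1)}\Big(m(\tau_2)\Im M+s\int_{\tau_2}^{\tau_1}Xm\,d\tau\Big),
\end{equation}
with equality if $b=0$. Thus $Y(\tau_1)\leq C_\ell X_1$. If instead $\tau_0\geq\tau_1$, then $Y(\tau^\sharp)=0$, and $D\leq A$ gives $X(\tau^\sharp)<5L$. In both cases \eqref{adi2} yields
\begin{equation}\label{YX}
Y\leq C_\ell X\qquad\text{on }[\tau^\sharp,\infty).
\end{equation}

At $X=5L$ we therefore have $W\leq Y^2+LX+A\leq C_\ell L^2$ and $\Theta\leq C_\ell L^{4/\beta}$. For $X\geq5L$ we have $Y^2\geq X^2/4-LX-A$, so $X/Y-2\lesssim L/X$. Now \eqref{Theta} gives $g\leq C_\ell L^2$. This excludes $g=GL^2$ for large $G$.

If $\omega=-L$, then $Y^2\geq W-A$ and $K\geq\Lambda_0/A$ give $Y(\tau^\sharp)\geq1$. So $\tau^\sharp=\tau_1$, where $X_1\leq\Lambda_0^2/L$. This contradicts \eqref{YX} for large $L$.

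\subsubsection{Convergence to $P_*$}\label{conv}
Consider the points of the side $\omega=L$ where $b\leq0$ and $\tau_0<\tau_1$. They belong to $\Sigma$, and they include all zeros of $b$ on this side. Let $\rho=\sqrt{LX}$.

By \eqref{YX}, $X$ and $Y$ are $O(1/L)$ for $\tau\geq\tau_1$ and bounded $\rho$, while $W\leq Y^2+\rho^2+A$. Hence $\Lambda=\rho$ there, and $X_1=\Lambda_0^2/L$. As $L\to\infty$, every limit of $(W,h)$ comes from a solution of \eqref{inner} satisfying \eqref{adi1} for $\rho\geq\Lambda_0$. By Lemma \ref{star} this solution is $P_*$. Consequently, uniformly over these points,
\begin{equation}\label{near}
\|p-p_*\|_{C^1[\tau_2,\tau_1]}\to0\quad\text{as }L\to\infty,\qquad p_*=P_*(\rho)/P_*(\Lambda_0).
\end{equation}
In particular $|p(\tau_2)|$ is bounded below.

\subsubsection{Uniqueness of the zero of $b$}
On the side $\omega=L$ we have $b<0$ at $g=0$ and $b>0$ at $g=GL^2$. We show that $b$ has only one zero there. Suppose that there are two, and write $[f]$ for the difference of the two values of a quantity $f$.

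Let $\bar\Lambda=\max\{\sqrt{LX},X\}$. Both solutions satisfy $Y\leq2\bar\Lambda$ on $[\tau_1,\infty)$. Indeed, for $X\leq L/C_\ell^2$ this follows from \eqref{YX}, and by the end of that range \eqref{adi2} has reduced $Y/X$ to at most $2$. So both satisfy $K\sim\bar\Lambda$, with constants depending only on $A$. Put
$$y=\big([Y]^2\bar\Lambda^{-2}+[W]^2\bar\Lambda^{-4}\big)^{1/2},\qquad z=\big([z_1]^2+[z_2]^2K^{-2}\big)^{1/2},$$
where $K$ refers to the first solution. If $f$ has degree $j$, then $|[f]|\lesssim\bar\Lambda^jy$. Subtracting the equations \eqref{slow} and \eqref{z} for the two solutions, and using \eqref{adi1}, we get
$$|\dot y|\leq C_0(y+z),\qquad|\dot z|\leq C_0z+C_N\bar\Lambda^{-2N}y,$$
where $C_0$ depends only on $A$.

Since $[W]\to[g]\neq0$, we have $z/y=O(\bar\Lambda^{1-2N})$ at infinity. As long as $z\leq y$,
$$\Big|\frac d{d\tau}\frac zy\Big|\leq3C_0\frac zy+C_N\bar\Lambda^{-2N}.$$
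For large $N$ and $\Lambda_0$, integration from infinity shows that $z\leq y$ and $y>0$ on all of $[\tau_1,\infty)$. Next, $[W]=[Y^2]+[D]$ and $|[D]|\lesssim\bar\Lambda y$, so $y\lesssim|[Y]|/\bar\Lambda$. At $\tau_1$ we conclude that
$$[Y]\neq0,\qquad|[W]|+|[h]|\leq C|[Y]|.$$

On the other hand, equality holds in \eqref{Y1}. By Lemma \ref{reg} and \eqref{near}, its right side is Lipschitz in $(W,h,Y)(\tau_1)$ with constant $C_\ell X_1$. Thus $|[Y]|\leq C_\ell L^{-1}|[Y]|$, which is impossible for large $L$. We denote the unique zero by $B$.

\subsubsection{Conclusion}
Suppose that no point of $\mathcal R$ gives a regular solution. For $\tau\in\R$ and $0\leq\nu\leq1$, put
$$\Phi(\tau,\nu)=\dot P-(M+i\nu)P .$$
By compactness and Lemma \ref{reg}, $\Phi(\tau,0)\neq0$ on all of $\mathcal R$ when $\tau$ is sufficiently negative. On $\partial\mathcal R$ we even have $\Phi(\tau,0)\neq0$ for all $\tau\leq\tau_2$. This follows from $J\leq0<\Im M$ if $\tau_0\geq\tau_1$, and from Lemma \ref{reg} otherwise. Hence $\Phi(\tau_2,0)$ has winding number zero along $\partial\mathcal R$. The same holds for $P(\tau^\sharp)$, as one sees by moving $\tau^\sharp$ to infinity. So
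$$\Phi(\tau_2,0)/P(\tau^\sharp)\quad\text{has a continuous argument }\vartheta\text{ on }\partial\mathcal R .$$

Let $O=(0,L)$. The points $O$ and $B$ divide $\partial\mathcal R$ into two closed arcs. Let $\Sigma_-$ be the one contained in the side $\omega=L$, and let $\Sigma_+$ be the other. We evaluate $\vartheta(B)$ along each, with $\Arg$ taking values in $[0,2\pi)$.

\textit{Along $\Sigma_+$.} Here $P\neq0$ on $[\tau_2,\infty)$. At $\tau_2$ the number $\mu-M$ avoids $[0,\infty)$, except possibly at $B$. For $g>0$ this holds because $b>0$. For $g=0$, \eqref{lin} says that
$$|\mu-iX/2+\kappa|<|M-iX/2+\kappa|,$$
which is incompatible with $\mu-M\geq0$ because $\Re M+\sigma>0$. Near $B$, the number $\mu-M$ approaches the real axis from above. We may therefore normalize $\vartheta$ so that
\begin{equation}\label{theta}
\vartheta=\Arg(\mu-M)(\tau_2)-\int_{\tau_2}^{\tau^\sharp}Y\,d\tau\qquad\text{on }\Sigma_+ .
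\end{equation}
At $B$ we have $Y>0$ on $[\tau_2,\tau^\sharp]$. Hence $\vartheta(B)\leq\pi$.

\textit{Along $\Sigma_-$.} Over each point of $\Sigma_-$, consider the path in the $(\tau,\nu)$-plane from $(\tau_2,0)$ to $(\tau_2,1)$ and then to $(\tau^\sharp,1)$. The function $\Phi$ does not vanish on this path. On the first segment this follows from $b\leq0$. On the second it follows from $J\leq0$ if $\tau_0\geq\tau_1$. If $\tau_0<\tau_1$, it follows from \eqref{near}, which shows that $\Phi(\tau,1)/P(\tau_1)$ is uniformly close to
$$\chi(\tau)=\dot p_*-(\Re M+i)p_* ,$$
a function bounded away from zero. So $\vartheta$ extends along these paths as a continuous argument of $\Phi/P(\tau^\sharp)$.

Over $O$ we have $P\neq0$ and $\Im(\mu-M-i\nu)<0$ along the whole path. By \eqref{theta}, $\vartheta\in(\pi,2\pi)$ at its end $(\tau^\sharp,1)$. Over every point of $\Sigma_-$ we have $Y(\tau^\sharp)<1$, so at $(\tau^\sharp,1)$ the quotient $\Phi/P=\mu-M-i$ stays in the lower half-plane. Hence $\vartheta\in(\pi,2\pi)$ at $(\tau_1,1)$ over $B$.

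Now we follow the path over $B$ backwards. The curve $\chi$ meets the real axis exactly at the zeros of $p_*$. As $\tau$ decreases, each crossing is counterclockwise, because $\Re\chi=\dot p_*$ at the crossing and $\Im\chi=-p_*$. There is at least one crossing, and $p_*(\tau_2)\neq0$. So $\vartheta>2\pi$ at $(\tau_2,1)$. On the remaining segment $\Phi$ moves along a straight line which avoids $0$, and its argument changes by less than $\pi$. Hence $\vartheta(B)>\pi$.

This contradiction proves Proposition \ref{Prop}. \qed

\section{Nonlinear estimates}\label{sec3}
From now on we assume \eqref{range}, we allow $0\leq\alpha<2$, and we fix a profile $Q$. Constants may depend on $Q$. We write
$$V_f=|x|^{-\alpha}|f|^\beta,\qquad F(f)=V_ff,\qquad E(f)=\frac12\|\nabla f\|_{L^2}^2-\frac1{\beta+2}\int V_f|f|^2,$$
and $\langle f,f'\rangle=\Re\int f\bar f'$. The equation is then $i\partial_tu=E'(u)=-\Delta u-F(u)$.

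We use the standard $H^1$ theory \cite{GS,C}. Solutions exist locally, are unique in $L^\infty_tH^1$, are continuous in $H^1$, conserve mass and energy, and can be continued as long as the $H^1$ norm stays bounded. By uniqueness and local compactness, a sequence of solutions which is bounded in $L^\infty_tH^1$ has a subsequence converging weakly in $H^1$, at each time, to a solution.

\subsection{The approximate solution}
By Lemma \ref{tame}, $Q=kr^{-\kappa}q$ with $k\neq0$. By \eqref{flux} and regularity, $J>0$, so $Q$ has no zero. Hence $|Q|\sim(1+r)^{-\sigma}$ and $Q\in\dot H^1$. The function $Z=rQ'+\kappa Q$ belongs to $H^1$ and satisfies $|Z|\lesssim|Q|$. It is nonzero, and
$$\partial_tS=\lambda^{-2-\kappa}Z(\cdot/\lambda).$$

Let $\varphi>0$ be smooth and radial, with $\varphi=1$ for $|x|\leq1$ and $\varphi=|x|^{-d}$ for $|x|\geq2$. Put $u_*=k|x|^{-\kappa}\varphi$.

\begin{lem}\label{app}
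For each $N\geq1$ there are $T_N>0$ and a radial $U\in C^1([-T_N,0);H^1)$ with the following properties. We have $U=S$ for $|x|\leq1/2$, and $U(t)\to u_*$ in $H^1(|x|>1/2)$ as $t\uparrow0$. With $C$ independent of $N$,
$$|U|\leq C(\lambda+|x|)^{-\sigma},\qquad|\partial_tU|\leq C\lambda^{-2}|U|,\qquad\|E'(U)\|_{L^2}\leq C\lambda^{s_c-2}.$$
The error $R=i\partial_tU-E'(U)$ is continuous in $H^1$, and $\|R\|_{H^1}\leq C_N\lambda^{2N}$.
\end{lem}

\begin{proof}
On compact subsets of $\{x\neq0\}$, all space derivatives of $S$ are bounded and $|S|$ is bounded below, up to $t=0$. By the equation, $S$ is smooth there up to $t=0$, with $S(0)=k|x|^{-\kappa}$.

Let $u_*\sum_jt^jv_j(x)$, with $v_0=1$, be the formal power series solution on $|x|\geq1/2$. The equation for $u/u_*$ has coefficients which are bounded together with all their derivatives, so each $v_j$ has this property too. For $|x|\leq1$ the series is the Taylor series of $S$. Put
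$$U=\chi S+(1-\chi)u_*\sum_{j\leq N}t^jv_j,$$
where $\chi\in C_c^\infty(|x|<1)$ is radial and equals $1$ for $|x|\leq1/2$. Then $R=0$ for $|x|\leq1/2$, and $|R|+|\nabla R|\leq C_N|t|^N|u_*|$ elsewhere. The other bounds hold for $S$, and they hold on $|x|\geq1/2$ if $T_N$ is small.
\end{proof}

A dyadic partition of unity splits $U$ into a part bounded in $H^1$ and pieces $U_j$, indexed by $\lambda\lesssim2^j\leq1$, with
$$\|U_j\|_{L^2}+2^j\|\nabla U_j\|_{L^2}\lesssim2^{js_c}.$$
So $U$ is bounded in $H^s$ for each $s<s_c$. By dominated convergence in $L^2$ and interpolation,
\begin{equation}\label{Ulim}
U(t)\to u_*\quad\text{in }H^s\text{ for all }s<s_c .
\end{equation}
Interpolation also gives $|\langle U_i,U_j\rangle_{\dot H^{s_c}}|\lesssim2^{-c|i-j|}$. Together with Hardy's inequality $\||x|^{-s_c}U\|_{L^2}\lesssim\|U\|_{\dot H^{s_c}}$, this yields
\begin{equation}\label{Ulog}
\|U(t)\|_{\dot H^{s_c}}^2\sim\log(1/\lambda).
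\end{equation}

\subsection{The energy near $U$}
We use the scale-invariant norms
$$|w|_\lambda=\|\lambda^\sigma w(\lambda\,\cdot)\|_{L^2}=\lambda^{-s_c}\|w\|_{L^2},\qquad\|w\|_\lambda=\|\lambda^\sigma w(\lambda\,\cdot)\|_{H^1}.$$
By considering $|w|\leq|U|/2$ and $|w|>|U|/2$ separately, one checks that
\begin{equation}\label{pt}
\begin{gathered}
|F(U+w)-F(U)|\lesssim(V_U+V_w)|w|,\\
|U|\,|F(U+w)-F(U)-F'(U)w|\lesssim(V_U+V_w)|w|^2 .
\end{gathered}
\end{equation}
Let $\mathcal Q(w)=\lambda^{2-2s_c}\big(E(U+w)-E(U)-\langle E'(U),w\rangle\big)$.

\begin{lem}\label{en}
There is $\varepsilon_0>0$, independent of $N$, such that for $\|w\|_\lambda,\|w'\|_\lambda\leq\varepsilon_0$ and all $f\in H^1$,
\begin{gather}
\lambda^{2-2s_c}\int(V_U+V_w)|f|^2\lesssim\|f\|_\lambda^2,\label{en1}\\
\tfrac14\|w\|_\lambda^2-C|w|_\lambda^2\leq\mathcal Q(w)\leq C\|w\|_\lambda^2,\label{en2}\\
\lambda^{2-2s_c}|E(U+w)-E(U+w')|\lesssim\|w-w'\|_\lambda .\label{en3}
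\end{gather}
\end{lem}

\begin{proof}
After rescaling we may take $\lambda=1$. Then $V_U\lesssim|x|^{-\alpha}$ and $\|E'(U)\|_{L^2}\lesssim1$. Since $\alpha<2\leq d$ and $s_c<1$, the H\"older and Sobolev inequalities give, for every $\varepsilon>0$,
$$\int V_U|f|^2\leq\varepsilon\|\nabla f\|_{L^2}^2+C_\varepsilon\|f\|_{L^2}^2,\qquad\int V_w|f|^2\lesssim\|w\|_{H^1}^\beta\|f\|_{H^1}^2 .$$
This proves \eqref{en1}. It also proves \eqref{en2}, because
$$\mathcal Q(w)=\tfrac12\|\nabla w\|_{L^2}^2+O\Big(\int(V_U+V_w)|w|^2\Big).$$
Finally, $E'(U+w)$ is bounded in $H^{-1}$ by \eqref{pt} and \eqref{en1}, which gives \eqref{en3}.
\end{proof}

\subsection{Linear equations with a potential}
Since $s_c<1$, we can fix $p\geq2$ with $H^1\subset L^p$, and then $a$ with $\frac\alpha d+\frac\beta p<\frac1a<\frac2d$. Let $\mathcal V=L^a+L^\infty$. By H\"older's inequality,
$$\||x|^{-\alpha}|f|^\theta\|_{\mathcal V}\lesssim\|f\|_{H^1}^\theta\qquad(0\leq\theta\leq\beta).$$
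Consequently, with $\theta=\min\{\beta,1\}$,
\begin{equation}\label{hol}
\|F'(f_0+f)-F'(f_0)\|_{\mathcal V}\lesssim\|f\|_{H^1}^\theta\qquad\text{if }\|f_0\|_{L^\infty}+\|f\|_{H^1}\lesssim1 .
\end{equation}

Let $B(t,x)$ take values in the real-linear maps of $\mathbb C$, with $B\in L^\infty_t\mathcal V$, and consider
\begin{equation}\label{B}
i\partial_tv+\Delta v+Bv=0 .
\end{equation}
We use the Strichartz estimates \cite{KT} for the admissible pair $(q,2a')$. Here $q>2$, so H\"older's inequality in time gains a positive power of the length of the interval. Hence \eqref{B} is well-posed in $L^2$ on bounded intervals. Its propagator is bounded, and it is Lipschitz in operator norm as a function of $B$, uniformly on bounded subsets of $L^\infty_t\mathcal V$.

\section{The blow-up in $H^1$}\label{sec4}
Here we prove Theorem \ref{Thm2}. Let $t_n\uparrow0$. Let $u=U+w$ be the solution with $w(t_n)=0$, considered for $t\leq t_n$ as long as $\|w\|_\lambda\leq\varepsilon_0$.

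From conservation of energy, together with $E'(U)=i\partial_tU-R$ and $\partial_tu=-iE'(u)$, we obtain
\begin{multline*}
\frac d{dt}\big(E(u)-E(U)-\langle E'(U),w\rangle\big)\\
=-\big\langle\partial_tU,F(u)-F(U)-F'(U)w\big\rangle-\big\langle R,i(E'(u)-E'(U))\big\rangle .
\end{multline*}
The differentiation is justified because $w$ and $E'(U)$ belong to $C_tH^1\cap C_t^1H^{-1}$. We also have
$$\frac d{dt}\|w\|_{L^2}^2=2\big\langle i(F(u)-F(U)+R),w\big\rangle .$$

By \eqref{en2}, the quantity $\mathcal N=\mathcal Q(w)+C|w|_\lambda^2$ is comparable to $\|w\|_\lambda^2$ for a suitable $C$. Using $|\partial_tU|\lesssim\lambda^{-2}|U|$, \eqref{pt} and \eqref{en1} in the two identities, we get
$$\Big|\frac{d\mathcal N}{d\log\lambda}\Big|\leq C_0\mathcal N+C_N\lambda^{2N}\mathcal N^{1/2},$$
with $C_0$ independent of $N$. Fix $N>C_0+2$. Gronwall's inequality gives $\|w\|_\lambda\leq C_N\lambda^{2N}$. So the solution exists on $[-T,t_n]$, with $T>0$ independent of $n$.

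Passing to a weak limit, we obtain a radial solution $u^0\in C([-T,0);H^1)$ with
\begin{equation}\label{u0}
\|u^0(t)-U(t)\|_\lambda\lesssim\lambda^{2N}.
\end{equation}
Since $\nabla(U-S)$ is bounded in $L^2$ and $s_c<1$, it follows that $\lambda^\kappa u^0(t,\lambda\,\cdot)\to Q$ in $\dot H^1$. The growth of the critical norm follows from \eqref{Ulog}. Together with Proposition \ref{Prop}, this proves Theorem \ref{Thm2}. \qed

\section{The non-uniqueness in $H^s$}\label{sec5}
We shall construct infinitely many solutions which, like $u^0$, converge to $u_*$ as $t\uparrow0$. Reversing time then gives Theorem \ref{Thm1} and Corollary \ref{cor}. In the first two subsections all functions are radial, and $\|\cdot\|$ denotes the $L^2$ norm or the corresponding operator norm.

\subsection{The linearized flow}
Let $\mathcal U_B$ be the propagator of \eqref{B} from $t=-1/2$ to $t=-2$, that is, from $\lambda=1$ to $\lambda=2$. Define
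$$\mathcal Df=2^\kappa f(2\,\cdot),\qquad\mathcal L=\mathcal D\,\mathcal U_{F'(S)} .$$
The operator $\mathcal L$ is real-linear and invertible, and its spectrum means that of its complexification.

\begin{lem}\label{spec}
The spectral radius $\varrho$ of $\mathcal L$ satisfies $\varrho\geq4^{1-s_c}>1$. There are $\zeta\in C_c^\infty$ and integers $j,j'\geq0$ such that
$$\|\mathcal L^n\zeta\|\sim(1+n)^j\varrho^n,\qquad\|\mathcal L^n\|\lesssim(1+n)^{j'}\varrho^n,$$
and the sequence $\mathcal L^n\zeta/\|\mathcal L^n\zeta\|$ is relatively compact in $L^2$.
\end{lem}

\begin{proof}
Since $F'(S)$ is symmetric, $\mathcal U_{F'(S)}$ preserves the form $\langle if,f'\rangle$. Hence
$$\langle i\mathcal Lf,\mathcal Lf'\rangle=4^{-s_c}\langle if,f'\rangle .$$
The function $\partial_tS$ solves the linearized equation, and so $\mathcal LZ=Z/4$. It follows that
$$\langle iZ,\mathcal Lf\rangle=4^{1-s_c}\langle iZ,f\rangle\qquad\text{for all }f,$$
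and therefore $\varrho\geq4^{1-s_c}$.

Next we show that $\mathcal U_{F'(S)}-\mathcal U_0$ is compact. Let $f_n\rightharpoonup0$ in $L^2$, and let $v_n$ be the free solutions with these data. Then $v_n\to0$ in $L^2_{t,x}$ on compact sets, by local smoothing \cite{CS} and the equation. Up to an arbitrarily small error in $L^\infty_t\mathcal V$, the potential $F'(S)$ is bounded and has compact support. So $F'(S)v_n\to0$ in the dual Strichartz space, and hence $(\mathcal U_{F'(S)}-\mathcal U_0)f_n\to0$ in $L^2$.

Thus $\mathcal L$ is a compact perturbation of $\mathcal D\,\mathcal U_0$, which has norm $2^{-s_c}<1$. Its spectrum outside the unit disc therefore consists of finitely many eigenvalues of finite multiplicity. Choose $\zeta\in C_c^\infty$ with nonzero spectral projection onto the eigenvalues of modulus $\varrho$. The assertions follow from the Jordan form on this finite-dimensional space.
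\end{proof}

\subsection{The case $s<s_c$}
Let $\lambda_0$ and $\delta$ be small. Put $\lambda_i=2^{-i}\lambda_0$ and $t_i=-\lambda_i^2/2$. For a solution $u$, write
$$f_i=\lambda_i^\kappa(u-u^0)(t_i,\lambda_i\,\cdot).$$
Given $n$, let $u$ be the solution with $f_n=\delta\zeta/\|\mathcal L^n\zeta\|$, and let $g_i=\mathcal L^{n-i}f_n$ for $0\leq i\leq n$. By Lemma \ref{spec},
$$\|g_0\|=\delta,\qquad\|g_i\|\lesssim\delta\varrho^{-i},\qquad\|f_n\|_{H^1}\lesssim\delta\varrho^{-n}.$$
We claim that $u$ exists on $[t_0,t_n]$, that $\|u-U\|_\lambda\leq\varepsilon_0$ there, and that
\begin{equation}\label{claim}
\|f_i-g_i\|\leq\tfrac14\delta\varrho^{-i}\qquad(0\leq i\leq n).
\end{equation}
The smallness required of $\lambda_0$ and $\delta$ will not depend on $n$.

Let $e=E(u)-E(u^0)$, which is constant in time. By \eqref{en3} at time $t_n$, we have $|e|\lambda_n^{2-2s_c}\lesssim\delta\varrho^{-n}$. Since $\varrho\geq4^{1-s_c}$, this gives
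$$|e|\lambda_i^{2-2s_c}\lesssim\delta\varrho^{-i}\qquad(0\leq i\leq n).$$
As long as $\|u-U\|_\lambda\leq\varepsilon_0$, Lemma \ref{en}, \eqref{u0} and the bound on $E'(U)$ give
\begin{equation}\label{H1}
\|u-U\|_\lambda^2\lesssim|u-u^0|_\lambda+|e|\lambda^{2-2s_c}+\lambda^2 .
\end{equation}

We argue by downward induction. Suppose that the claim holds on $[t_i,t_n]$, and rescale by $\lambda_i$, so that $[t_{i-1},t_i]$ becomes $[-2,-1/2]$. The difference $u-u^0$ solves \eqref{B} with
$$B=\int_0^1F'\big(u^0+\nu(u-u^0)\big)\,d\nu .$$
This potential is bounded in $\mathcal V$ as long as $\|u-U\|_\lambda\leq\varepsilon_0$. Hence $|u-u^0|_\lambda\lesssim\|f_i\|\lesssim\delta\varrho^{-i}$, and \eqref{H1} yields
$$\|u-U\|_\lambda^2\lesssim\delta\varrho^{-i}+\lambda_i^2\ll\varepsilon_0^2 .$$
So the solution continues to $t_{i-1}$.

In the rescaled variables, $F'(U)-F'(S)$ is supported in $|x|\geq1/(2\lambda_i)$ and is $O(\lambda_i^2)$. Together with \eqref{hol}, this shows that
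$$f_{i-1}=(\mathcal L+\mathcal K_i)f_i,\qquad\|\mathcal K_i\|\lesssim(\delta\varrho^{-i}+\lambda_i^2)^{\theta/2}.$$
The same holds at all earlier steps. Therefore
\begin{align*}
\|f_{i-1}-g_{i-1}\|&\leq\sum_{l=i}^n\|\mathcal L^{l-i}\|\,\|\mathcal K_l\|\,\|f_l\|\\
&\lesssim\delta\varrho^{-i}\sum_{l\geq i}(1+l-i)^{j'}\big(\delta\varrho^{-l}+4^{-l}\lambda_0^2\big)^{\theta/2}\lesssim\delta\varrho^{-i}(\delta+\lambda_0^2)^{\theta/2}.
\end{align*}
This proves \eqref{claim}.

Now let $n\to\infty$. Along a subsequence, $g_0$ converges strongly in $L^2$ by Lemma \ref{spec}, and $u$ converges weakly to a solution $u^\delta\in C([t_0,0);H^1)$. This limit satisfies
$$\|u^\delta(t)-U(t)\|_\lambda\leq\varepsilon_0,\qquad\tfrac34\delta\leq|(u^\delta-u^0)(t_0)|_{\lambda_0}\leq\tfrac54\delta .$$
The second estimate shows that the solutions with $\delta=2^{-l}$, $l$ large, are pairwise distinct. The first gives $\|u^\delta-U\|_{H^s}\lesssim\lambda^{s_c-s}$ for $0\leq s\leq1$. So, by \eqref{Ulim}, every $u^\delta(t)$ converges to $u_*$ in $H^s$ for all $s<s_c$.

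It follows that the functions $\overline{u^\delta(-t)}$ are infinitely many solutions of \eqref{INLS} in $\bigcap_{s<s_c}\mathcal X^s_T$, with $T=-t_0$ and $u_0=\bar u_*$. They conserve mass up to $t=0$ by continuity in $L^2$. If $\varepsilon_0$ is small compared with $\|\nabla Q\|$, they satisfy $\|\nabla u(t)\|\sim t^{-(1-s_c)/2}$. Finally,
$$\|F(u)\|_{H^{-1}}\lesssim\Big(\int V_u|u|^2\Big)^{\frac{\beta+1}{\beta+2}}\lesssim t^{s_c-1}$$
is integrable near $t=0$, so Duhamel's formula holds on $[0,T]$.

\subsection{The critical case}
Let $d\geq3$, and let $u,v\in\mathcal X_T^{s_c}$ be solutions with the same datum. Their difference $w$ solves \eqref{B} with $|B|\lesssim V_u+V_v$.

The ranges of $u$ and $v$ are compact in $H^{s_c}\subset L^{d/\sigma}$. So $|u|^\beta+|v|^\beta$ is the sum of a bounded function and a function which is as small as we please in $L^\infty_tL^{d/(2-\alpha)}$. Also $|x|^{-\alpha}\leq\varepsilon|x|^{-2}+C_\varepsilon$. By H\"older's inequality in Lorentz spaces, $B$ is the sum of a bounded function and a small element of $L^\infty_tL^{d/2,\infty}$.

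For $t'>0$ we have $w\in L^2([t',T];L^{\frac{2d}{d-2},2})$, because $w$ is bounded in $H^1$ on $[t',T]$. The endpoint Strichartz estimates in Lorentz spaces \cite[Theorem 10.1]{KT} therefore give
$$\sup_{t'\leq t\leq T}\|w(t)\|\leq C\|w(t')\|,$$
with $C$ independent of $t'$. Letting $t'\to0$ we obtain $w=0$. This completes the proofs of Theorem \ref{Thm1} and Corollary \ref{cor}. \qed

\end{document}
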